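\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{Thm}{Main Theorem}
\newtheorem*{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\CM}{\mathcal M}
\newcommand{\CT}{\mathcal T}
\newcommand{\CL}{\mathcal L}
\newcommand{\CP}{\mathcal P}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Pic}{\operatorname{Pic}}

\title{The Severi problem for toric surfaces in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification: Primary -- 14H10; Secondary -- 14M25, 14T20}

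\begin{document}

\begin{abstract}
We classify the irreducible components of the variety of curves of given genus and tangency profile on any projective toric surface, in any characteristic, provided that the curves have at least ten transverse intersections with one toric divisor. We also determine on which components the general curve is nodal. This solves the Severi problem on every toric surface for all but finitely many polarizations.
\end{abstract}

\maketitle

\section{Introduction}

Since Harris proved that the plane curves of given degree and geometric genus form an irreducible family \cite{Har86}, the corresponding question has been studied on many other surfaces. Toric surfaces are a natural class to consider, because their curves are accessible to tropical methods \cite{Mik05}. In characteristic zero, irreducibility was proved for Hirzebruch surfaces \cite{Tyo07} and for plane curves with tangency conditions along a line \cite{Zah19}. For genus small with respect to the degree, see \cite{Bou16}.

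In general, Severi varieties of toric surfaces are reducible \cite{Tyo13,Tyo14}. Working over $\mathbb C$, Lang and Tyomkin \cite{LT23} bounded the number of components from below by the number of certain sublattices, and predicted that the bound is sharp for sufficiently ample polarizations. Positive characteristic brings further difficulties. The general curve of a component need not be nodal \cite{Tyo13}, and it need not degenerate to a general rational curve \cite{CHT22}. Thus Harris' strategy cannot be followed as it stands.

The closest earlier results are due to Christ, He, and Tyomkin. They treated the plane in any characteristic \cite{CHT23}. For $h$-transverse polygons they obtained degenerations to rational curves in characteristic zero or large, and deduced irreducibility in many cases in characteristic zero from the work of Lang \cite{CHT22,Lan20}. In \cite{CHT24a} they established balancing properties of tropical moduli maps. These reduce irreducibility to a connectedness problem for tropical curves, which they solved for a class of $h$-transverse polygons in \cite{CHT24b}. Their arguments use floor decompositions. In this paper we apply the balancing properties to polygons of arbitrary shape, with tangency conditions along all toric divisors, in any characteristic.

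We now state the results. Let $k$ be an algebraically closed field of characteristic $p\ge0$. Let $\nabla=\big((a_i,b_i)\big)_{i=1}^n$ be a sequence of non-zero vectors in $\ZZ^2$ that span $\RR^2$ and sum to zero. It determines a lattice polygon $\Delta$ with these outer normals, and hence a polarized toric surface $(X,\CL)$. Consider smooth marked curves $(C,p_1,\dots,p_n)$ of genus $g$ with rational functions $x,y$ such that
\[\dv(x)=-\sum a_ip_i,\qquad \dv(y)=-\sum b_ip_i.\]
The map $f=(x,y)\colon C\to X$ meets the toric boundary at $p_i$ with multiplicity $\gcd(a_i,b_i)$. Let $V_{g,\nabla}$ be the moduli space of such maps that are birational onto their images. The \emph{index} $r(V)$ of an irreducible component $V$ is the largest $r$ such that $x$ is an $r$-th power on the general curve of $V$.

\begin{Thm}
Let $g\ge1$, and assume that $(0,-1)$ occurs in $\nabla$ at least ten times. Place the bottom side of $\Delta$ on the horizontal axis. Then:
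\begin{enumerate}
\item The index is a bijection between the irreducible components of $V_{g,\nabla}$ and the positive common divisors $r$ of $a_1,\dots,a_n$ for which $|\Delta^\circ\cap(\ZZ\times r\ZZ)|\ge g$. We denote the component of index $r$ by $V_g^r$.
\item The closure of $V_g^r$ in $|\CL|$ contains $V_{g'}^r$ for all $1\le g'\le g$.
\item The general curve of $V_g^r$ is nodal if and only if $p\nmid r$.
\item The monodromy group of the nodes of the general curve of $V_g^1$ is the full symmetric group.
\end{enumerate}
\end{Thm}

Let $V^{\rm irr}_{g,\Delta}\subset|\CL|$ be the Severi variety of integral curves of geometric genus $g$ that avoid the torus-fixed points.

\begin{Cor}
Let $\Delta$ be a lattice polygon with a side of integral length at least ten, and let $g\ge1$. In any characteristic, the irreducible components of $V^{\rm irr}_{g,\Delta}$ are in bijection with the affine sublattices of $\ZZ^2$ that contain $\partial\Delta\cap\ZZ^2$ and have at least $g$ points in $\Delta^\circ$. The general curve of a component is nodal if and only if $p$ does not divide the index of the sublattice.
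\end{Cor}

On a given toric surface, singular or not, the hypothesis excludes only finitely many polarizations. So the prediction of Lang and Tyomkin holds, and it holds in every characteristic. Some hypothesis is necessary, because the kites of \cite{LT23} have additional components. We do not claim that the number ten is optimal, and we do not treat polygons all of whose sides are shorter.

The proof has three parts. In \S\ref{sec:embedded} we glue a flat surface from the triangles dual to the vertices of a tropical curve, and maximize its area over the tropicalization of a component. At the maximum the surface is $\Delta$ itself, so every component contains curves with embedded tropicalization. This holds for any $\nabla$ and replaces floor decompositions. In \S\ref{sec:degeneration} we find a piece of such a curve that has small genus and carries the ten transverse points, and use it to reduce the genus. The reduction stops at genus one. There Igusa's theorem gives irreducibility, and we compute the monodromy of the nodes in \S\ref{sec:one}. The concluding argument with branches in \S\ref{sec:main} goes back to Severi and Harris. The idea of producing degenerations from contracted edges comes from \cite{CHT23,CHT22}, and modular curves were used for related purposes in \cite{CHT22,LT23}.

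\section{Notation and terminology}

We tropicalize over the algebraic closure $K$ of $k(\!(t)\!)$, and follow the conventions of \cite{CHT24a}.

\subsection{Parameterized curves}
Let $T$ be a torus of rank $\rho\in\{1,2\}$, and let $\nabla$ be a balanced sequence of $n$ non-zero vectors in $\ZZ^\rho$. We write $\CM_{g,\nabla}$ for the moduli space of parameterized curves of genus $g$ and degree $\nabla$, birational or not. It is a $T$-torsor over a closed substack of $\CM_{g,n}$ that is locally cut out by $\rho g$ equations. Hence its components have dimension at least
\[D:=n+(3-\rho)(g-1).\]
For $\rho=2$, a \emph{Severi component} is the closure in $\CM_{g,\nabla}$ of an irreducible component of $V_{g,\nabla}$. It has dimension exactly $D=n+g-1$ by \cite[Theorem 1.2(1)]{Tyo13}.

When $(0,-1)$ occurs at least ten times, we fix ten occurrences and speak of the \emph{unit points} and the \emph{unit legs}. We do not order these ten points. Accordingly, tropical curves are considered up to permutations of the unit legs.

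\subsection{Cells}
For a combinatorial type $\Theta$, let $M_\Theta$ be the cone of parameterized tropical curves $h\colon\Gamma\to\RR^\rho$ of this type. The edge lengths $\ell(e)$ satisfy $\rho\,b_1(\Gamma)$ linear equations, which say that the cycles close up. A weightless type is \emph{regular} if these equations are independent. Equivalently, there is no non-zero cycle $\psi\in H_1(\Gamma,\RR^\rho)$ whose coefficient on each edge is orthogonal to the slope of that edge. A \emph{cell} is a regular $3$-valent type with $M_\Theta\ne\emptyset$. For a cell, $\dim M_\Theta=D$. There are finitely many types of given genus and degree \cite[\S2]{Tyo13}.

For $\rho=2$, a $3$-valent vertex is \emph{non-degenerate} if its slopes span the plane. If $\psi$ as above vanishes on one edge or leg at such a vertex, then it vanishes on all three. Thus, a weightless type all of whose vertices are non-degenerate is regular. We call such types non-degenerate. For $\rho=1$, regularity means that no cycle consists of edges of slope zero.

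\begin{defn}
A cell with unit legs is \emph{separated} if a general curve of this type has the following two properties. Some unit leg lies on a line that contains no other downward leg. Legs with the same direction, other than downward, lie on distinct lines.
\end{defn}

The first property implies that a map $f$ with such a tropicalization is birational onto its image. Indeed, $f$ is unramified at the corresponding unit point, and no other point has the same image.

\subsection{Consequences of balancing}
Let $V$ be an irreducible component of $\CM_{g,\nabla}$. Let $\Sigma(V)$ be the closure of the set of tropicalizations of its $K$-points, and let $\CT(V)$ be the set of cells $\Theta$ with $\overline M_\Theta\subseteq\Sigma(V)$. We use the following results of Christ, He, and Tyomkin \cite[Theorem 3.1, Corollary 3.3, and their proofs]{CHT24a}.

\begin{itemize}
\item[(B1)] An alteration of $V$ has a strictly semistable model, with skeleton $\Lambda$, such that $\Sigma(V)$ is the image of a piecewise integral affine map $\alpha$ defined on $\Lambda$. A face $W$ of $\Lambda$ corresponds to a stratum of dimension $\dim V-\dim W$ in the special fiber, along which the dual graph of the stable curve is constant. The face is the product of a simplex and an orthant whose rays correspond to horizontal boundary divisors. Near the stratum, the smoothing parameters of the nodes, and the factors that normalize the coordinates of $f$ along the components, are monomials in the equations of the boundary divisors, up to units. Their exponents define $\alpha$.
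\item[(B2)] If $\Theta$ is weightless and $3$-valent, and $\Sigma(V)\cap M_\Theta$ has full dimension, then $\overline M_\Theta\subseteq\Sigma(V)$.
\item[(B3)] Consider a weightless type that is $3$-valent except for one $4$-valent vertex. If $\Sigma(V)$ contains one adjacent $3$-valent stratum, then it contains all of them.
\end{itemize}

\begin{lem}\label{lem:moves}
\begin{enumerate}
\item If the type of the tropicalization of some $K$-point of $V$ is a cell, then this cell belongs to $\CT(V)$.
\item Let $\Theta\in\CT(V)$, and suppose that at some point of $\overline M_\Theta$ exactly one edge has length zero. Then the three resolutions of the resulting $4$-valent vertex belong to $\CT(V)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The smoothing parameters of the nodes are formal coordinates on $\overline\CM_{g,n}$ at the stable reduction of the given curve. In these coordinates, the local tropicalization of any branch of the closure of $V/T$ has pure dimension $\dim V-\rho$ by \cite{PS13}. So the edge lengths of curves in $V(K)$ fill a set of dimension at least $D-\rho$ near the given lengths. The slopes are integral and depend continuously on the lengths, so they are constant nearby. Now apply (B2).

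(2) The length of the edge does not vanish identically on $M_\Theta$, so the contracted type is still regular. Therefore each resolution is regular, and its equations can be solved with a small positive length of the new edge. Now apply (B3).
\end{proof}

We refer to the operation in (2) as a \emph{move} on the edge. The next lemma allows us to work on a part of a tropical curve.

\begin{lem}\label{lem:zoom}
Assume that $\dim V=D$. Let $\Theta\in\CT(V)$, and let $F$ be a face of $\overline M_\Theta$ of codimension $s$. Let $\Theta_1,\dots,\Theta_m$ be the connected components of the subgraph contracted along $F$, with the adjacent edges regarded as legs, and let $g_i,\nabla_i$ be their genera and degrees. Then there is an irreducible $k$-variety $Z$ of reductions of curves in $V(K)$ that tropicalize to the interior of $F$, with the following properties for the natural map $Z\to\prod_i\CM_{g_i,\nabla_i}/T$.
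\begin{enumerate}
\item The tropicalizations of $K$-points of $Z$ that have type $(\Theta_1,\dots,\Theta_m)$ form an $s$-dimensional family.
\item For any $K$-point of $Z$, some curve in $V(K)$ has a tropicalization obtained from the type of $F$ by inserting, at the $m$ contracted vertices, small copies of the tropicalizations of the $m$ given curves.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a face $W'$ of $\Lambda$ whose image has full dimension in $\overline M_\Theta$ and meets $F$ in a subset of full dimension. Since $\dim\Lambda\le D$, the map $\alpha$ is injective on $W'$, and the preimage of $F$ is a face $W\subseteq W'$ of codimension $s$. Let $Z$ be the stratum of $W$. The components of the reduction and the normalized coordinates of $f$ define the map from $Z$.

A $K$-point of $Z$ specializes to a stratum of $\overline Z$, which corresponds to a face $W''\supseteq W$. Let $w$ be the vector of valuations, at this point, of the equations of the boundary divisors that contain this stratum but not $Z$. Take a point of $W''$ near the interior of $W$ whose corresponding coordinates are $\varepsilon w$, with $\varepsilon$ small and rational. By the monomial description in (B1), its image is the tropical curve required in (2). Taking $W''=W'$ and varying $w$ gives (1).
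\end{proof}

\section{Embedded tropicalizations}\label{sec:embedded}

In this section $\rho=2$. The following theorem does not require unit legs.

\begin{thm}\label{thm:embedded}
Let $V$ be a Severi component. There is a set $A\subseteq\Delta\cap\ZZ^2$, with $n$ points on $\partial\Delta$ and $g$ points in $\Delta^\circ$, such that $\CT(V)$ contains the dual type of every regular triangulation of $\Delta$ with vertex set $A$. The order of the legs along each side of $\Delta$ can be prescribed.
\end{thm}

We call such a set $A$ a \emph{configuration} of $V$.

\subsection{Proof of Theorem~\ref{thm:embedded}}

\subsubsection*{Step 1: $\CT(V)$ contains a non-degenerate cell}
Choose a curve in $V(K)$ through $n+g-1$ points with general tropicalizations. Let $h\colon\Gamma\to\RR^2$ be its tropicalization, without these points marked. Contracting the edges of slope zero and folding overlapping adjacent edges gives maps $\Gamma\to\Gamma'\to\Gamma''$. Here $\Gamma''$ is immersed, has at most $n$ legs, and satisfies $b_1(\Gamma'')\le g$. Since it passes through $n+g-1$ general points, \cite[Proposition 2.23]{Mik05} shows that $\Gamma''$ is $3$-valent, with $n$ legs and $b_1=g$. In particular it is non-degenerate.

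By balancing, $\Gamma'\to\Gamma''$ is surjective on each star. The sum of $(\text{valence}-2)$ over all points equals $2g-2+n$ for $\Gamma''$, and is at most this number for $\Gamma'$. Hence $\Gamma'=\Gamma''$. The stable curve $\Gamma$ has at most $2g-2+n$ vertices, so $\Gamma=\Gamma''$ as well. Lemma~\ref{lem:moves}(1) applies.

\subsubsection*{Step 2: The flat surface of a non-degenerate cell, and the facets of the cell}
Let $\Theta$ be non-degenerate. Each vertex $v$ has a dual lattice triangle $t_v$, whose outer normals are the slopes at $v$. Glue the triangles by translations along the sides dual to the edges. The result is a compact connected flat surface $S$, whose boundary sides are dual to the legs. Let $A\subset S$ be the set of corners. The angle at an interior point of $A$ is a multiple of $2\pi$.

For a curve $h$ of type $\Theta$, regard $h(v)$ as a constant $1$-form on $t_v$. Adjacent forms agree on the common side. This identifies $M_\Theta$ with an open cone in the space $H:=H^1(S,A;\RR)$ of simplicial cocycles. Each $\ell(e)$ is a linear function on $H$. It measures the convexity of a local primitive across the side dual to $e$.

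Let $Q_e$ be the plane quadrilateral formed by the two triangles adjacent to this side. Then $\ell(e)$ is a combination of the values of a primitive at the corners of $Q_e$, with coefficients given by their affine dependence. In particular:
\begin{equation}\label{eq:sign}
\text{if a corner of $Q_e$ has angle $\ge\pi$, then only this corner has a negative coefficient.}
\end{equation}

Let $e$ be contracted along a facet $F$ of $\overline M_\Theta$. We claim that either $e$ is the only contracted edge, or $Q_e$ has an angle $\ge\pi$ at an interior point of $A$ of total angle $2\pi$. This is a form of the classification of walls in \cite{GM07}; we include a proof.

Consider a linear relation on $H$ among the points $h(u)$, for $u$ in a set $U$ of vertices. It is given by a $1$-chain on the sides of the triangles $t_u$, and this chain is the boundary of a $2$-chain $\sum c_vt_v$. The function $c$ is constant on each component of $\Gamma\setminus U$, and vanishes on those that contain legs. By balancing, a component without legs is mapped into the convex hull of $h(U)$.

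Suppose that $U$ consists of two non-adjacent vertices. A non-degenerate vertex cannot have its star mapped into a segment, so $c$ is supported on $U$ and the relation is trivial. Thus,
\begin{equation}\label{eq:distinct}
\text{non-adjacent vertices have distinct images at a general point of $F$.}
\end{equation}
If $e$ shares a vertex with another contracted edge, it follows that $e$ lies on a $3$-cycle.

Suppose now that $e$ shares no vertex with a contracted edge, and that there is a second connected contracted subgraph $\Gamma_0$. By \eqref{eq:distinct}, each such subgraph is an edge or a $3$-cycle, so the edges leaving it span the plane. Let $U$ consist of the vertices of $e$ and $\Gamma_0$. The length of $e$ is proportional to that of an edge of $\Gamma_0$. At a general point of $F$ the set $h(U)$ has at most two points, so for this relation $c$ is again supported on $U$. The relation therefore follows from the equations of the subgraph spanned by $U$. Hence at least two edges join $e$ to $\Gamma_0$. They have the same direction, so they share no vertex. The three edges leaving a $3$-cycle are pairwise non-parallel, so $\Gamma_0$ is an edge.

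In both cases $e$ lies on a cycle that, for curves in $M_\Theta$, bounds a convex polygon: either a triangle, or a trapezoid in which $e$ joins the parallel sides. By balancing, the other edges at this cycle point outward. So the dual triangles surround a point of $A$, and their angles there are the exterior angles of the polygon. These sum to $2\pi$, and the two at the ends of $e$ sum to at least $\pi$. This proves the claim.

\subsubsection*{Step 3: Maximizing the area}
Choose a non-degenerate $\Theta\in\CT(V)$ for which $S$ has maximal area. Let $F$ be a facet along which only $e$ is contracted.

If $Q_e$ is strictly convex, then a move on $e$ flips its diagonal. The surface $S$ does not change, and the new cone lies on the other side of $F$ in $H$.

If $Q_e$ has an angle $>\pi$, then interchanging the two sides at this angle gives a strictly convex quadrilateral of larger area. A triangulation of it is dual to a resolution of the $4$-valent vertex. This contradicts maximality.

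Suppose that $Q_e$ has an angle equal to $\pi$, and let $e_1,e_2$ be dual to the two collinear sides. We claim that both are legs. Otherwise, use the resolution in which $e_1$ and $e_2$ start at a common vertex $w$. If both are bounded, then their far ends are distinct vertices by non-degeneracy. These have distinct images at a general point of $F$, by \eqref{eq:distinct} and because only $e$ is contracted. Slide $w$ until it reaches the nearer end, say the end $u$ of $e_1$. Now only $e_1$ has length zero. The new $4$-valent vertex is dual to a trapezoid, the Minkowski sum of $t_u$ and the side dual to $e_2$. Triangulating it gives a non-degenerate cell of $\CT(V)$. In this cell $Q_e$ has become a single triangle and $t_u$ has been replaced by the trapezoid. The area has increased, a contradiction.

Call a point of $A$ \emph{bad} if it is interior with angle $>2\pi$, or lies on $\partial S$ with angle $>\pi$. A locally convex function on $S$ that attains its maximum at a bad point is constant. Indeed, it is constant on the straight segments through that point, which fill an open sector, and the maximum principle applies.

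Suppose that $z\in A$ is bad. Let $\eta\in H$ be the coboundary of the function on $A$ that equals $1$ at $z$ and $0$ elsewhere. Follow a general ray in the direction $\eta$, starting in $M_\Theta$. If the length of $e$ decreases along the ray, then by \eqref{eq:sign} the quadrilateral $Q_e$ can have an angle $\ge\pi$ only at $z$. By Step 2 and the discussion above, the ray therefore leaves each cone through a flip. Only finitely many triangulations of $(S,A)$ occur, since the lengths of their sides are bounded. So the ray eventually stays in one cone. For that triangulation, the piecewise affine extension of our function is locally convex. It is then constant, so $A=\{z\}$.

If $A=\{z\}$, the same argument applies to any direction $\eta\in H$. So $\eta$ and $-\eta$ are both represented by forms with locally convex primitives. The sum of these forms is the differential of a locally convex function that vanishes on $\partial S$. This function attains its maximum at $z$, and hence is constant. Thus $\eta$ is represented by a constant form, and $n+g-1=\dim H=2$. Then $S$ is a single triangle, which contradicts $A=\{z\}$.

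So there are no bad points. By the Gauss--Bonnet formula, $S$ is a disc or an annulus with straight boundary. In the second case all legs would be parallel. Therefore $S$ is a convex polygon, that is, $S=\Delta$. The set $A$ has $n$ boundary points and $b_1(\Gamma)=g$ interior points.

\subsubsection*{Step 4: Conclusion}
The functions on $A$ for which every point is a vertex of the lower convex hull form a convex open cone. By Step 2, a general segment in this cone crosses only walls corresponding to flips. Hence all regular triangulations with vertex set $A$ belong to $\CT(V)$.

Finally, let $a,b,c\in A$ be consecutive points on a side of $\Delta$, and let $d\in A$ have minimal positive distance from this side. Choose a general convex function that is affine on the triangle $acd$. It defines a facet along which only the edge dual to $bd$ is contracted. A move on this edge interchanges the segments $ab$ and $bc$. \qed

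\subsection{Subpolygons}\label{subsec:gluing}
From now on we assume that there are ten unit legs. We choose configurations in which their dual segments are consecutive. They form a segment $\sigma$ of length ten in the bottom side of $\Delta$.

Consider a regular subdivision of $\Delta$ into a convex polygon $P\supset\sigma$ and triangles. Let $\Theta_P$ be a separated cell whose degree is dual to $P$, and fix a general curve of this type. The lines of its legs determine an order on the legs dual to each side of $P$ not contained in $\partial\Delta$, and hence a subdivision of this side. Subdivide the adjacent triangle accordingly, by segments from its opposite vertex. Attaching $\Theta_P$ to the dual graph of the resulting triangulation of $\Delta\setminus P$ gives a type, which we call an \emph{extension} of $\Theta_P$.

An extension is a separated cell. For regularity, note that every vertex outside $\Theta_P$ is joined to a leg through non-degenerate vertices, so a cycle $\psi$ as in the definition is supported on $\Theta_P$.

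\begin{lem}\label{lem:gluing}
Let $V$ be a Severi component, and suppose that $\CT(V)$ contains an extension of a separated cell $\Theta_P$. Then there is a Severi component $V_P$ with $\Theta_P\in\CT(V_P)$ such that $\CT(V)$ contains all extensions of all separated cells in $\CT(V_P)$, for the same subdivision.
\end{lem}

\begin{proof}
Let $\Theta_P$ have genus $g_P$ and $n_P$ legs, and let $m$ be the number of vertices of the subdivision outside $P$. Then $n+g=m+n_P+g_P$. The face $F$ dual to the subdivision has dimension $m+2$, and so has codimension $s=n_P+g_P-3$. The edges contracted along $F$ are those of $\Theta_P$ and those inside the subdivided triangles. The lengths of the latter are linear functions of the lengths of the former.

By Lemma~\ref{lem:zoom}(1), the image of $Z$ in the factor corresponding to $\Theta_P$ has dimension at least $s$. It contains birational maps, since $\Theta_P$ is separated. So it is dense in $V_P/T$ for a Severi component $V_P$, and $\Theta_P\in\CT(V_P)$.

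Apply Lemma~\ref{lem:zoom}(2) to a point of $Z(K)$ whose image has a general tropicalization in a given separated cell. The curve inserted at a subdivided triangle is a tree. All its legs but two are parallel and lie on distinct lines. Each branch off the path between the two remaining legs is mapped into a line, and so is a single leg. Thus we obtain the required extension, and Lemma~\ref{lem:moves}(1) applies.
\end{proof}

The lemma applies to any convex polygon $P\supset\sigma$ with vertices in a configuration $A$, and then $g_P=|A\cap P^\circ|$. Indeed, choose a general convex function that vanishes exactly on $P$ and has all points of $A\setminus P$ as vertices. A small perturbation of it gives a triangulation with vertex set $A$.

\section{Degeneration to smaller genus}\label{sec:degeneration}

Let $\CP$ be the space of curves in $|\CL|$ that avoid the torus-fixed points, together with boundary points $\xi_1,\dots,\xi_n$ on the divisors prescribed by $\nabla$, such that the curve cuts out $\sum\gcd(a_i,b_i)\xi_i$ on the boundary. The unit points are again unordered. For a Severi component $V$, we write $\overline V$ for the closure of its image in $\CP$.

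\begin{thm}\label{thm:degeneration}
Let $V$ be a Severi component of genus $g\ge2$ and index $1$. Then $\overline V$ contains a Severi component $U$ of degree $\nabla$ and genus $g-1$, with $p\nmid r(U)$. If $g=2$, then one can choose $U$ with $r(U)=1$.
\end{thm}

Call a cell \emph{good} if it is separated and has a non-separating edge of slope zero. The main task is to find a good cell in $\CT(V)$. We first do this in small genus, where the function $y$ imposes no conditions on $(C,x)$.

\subsection{Curves of small genus}
Let $V$ be a Severi component of genus $g\le4$, and let $\nabla'$ be the sequence of the non-zero $a_i$. Forgetting $y$ and the points with $a_i=0$ defines a map $\CM_{g,\nabla}\to\CM_{g,\nabla'}$. To specify a point in a fiber, one chooses the forgotten points other than the unit points, and then a general section of a line bundle of degree ten. By Riemann--Roch, the map is smooth with irreducible fibers. So $V$ is the preimage of a component $V'$ of $\CM_{g,\nabla'}$, which has the expected dimension.

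In a type of rank one, orient the edges of non-zero slope from left to right. A vertex with two incoming edges and one outgoing edge is a \emph{join}. A vertex with one incoming edge and two outgoing edges is a \emph{cut}. A \emph{bubble} is a cut both of whose outgoing edges end at the same join. Let $d$ be the degree of $x$. A \emph{chain} consists of a tree of joins, followed by $g$ consecutive bubbles on edges of slope $d$, followed by a tree of cuts. If $g=0$ and $\nabla'$ has two entries, the chain is a line, and the next lemma is vacuous.

\begin{lem}\label{lem:chain}
The set $\CT(V')$ contains a chain, and its two trees can be prescribed.
\end{lem}

\begin{proof}
A non-degenerate cell has no cycle of vertical edges. So its horizontal projection is a cell, and $\CT(V')\ne\emptyset$ by Lemma~\ref{lem:moves}(1). The edges of slope zero form a forest. A move on an edge at a leaf of this forest decreases their number. We may therefore assume that there are none. A $3$-valent type is then a cell if and only if it has no directed cycle. A move on an edge $u\to v$ is possible if there is no other directed path from $u$ to $v$. In particular, trees of joins and trees of cuts can be rearranged at will.

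We use induction on the number of vertices. If there are no joins, we are done. Otherwise choose a join $v$ all of whose ancestors are cuts. If $v$ has a parent, choose a parent $u$ that is not an ancestor of another parent. If $u$ and $v$ are joined by a single edge, a move replaces them by a join followed by a cut. The new join has fewer ancestors. If $u$ and $v$ form a bubble and $u$ has a parent $u'$, then a move on $u'u$ separates the starting points of the two edges of the bubble, and the previous case applies.

We arrive at a join of two legs, or at a bubble on an incoming leg. Remove this piece and apply induction to the rest. In the first case we obtain a chain. In the second case it remains to pass the bubble through a subsequent join. One move attaches the other incoming edge of that join to an edge of the bubble, and a second move brings it in front of the bubble.
\end{proof}

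\begin{lem}\label{lem:euclid}
If $g\ge2$, then $\CT(V')$ contains a cell with a non-separating edge of slope zero, obtained from a chain by moves that do not affect the two trees. If $g=2$ and $r(V)=1$, then the cell can be chosen so that its slopes have no common divisor.
\end{lem}

\begin{proof}
Consider consecutive bubbles with slopes $(a,d-a)$ and $(b,d-b)$, and make a move on the edge between them. If $a=b$, one resolution has the required edge of slope zero. If $a\ne b$, one resolution consists of two cuts and two joins, connected by three edges of slopes
\[\min(a,b),\qquad |a-b|,\qquad d-\max(a,b).\]
Rearrange the cuts so that the first of these edges splits off first, and the joins so that the second is joined last. Reversing the move now gives bubbles with $(a,b)$ replaced by $(\min(a,b),|a-b|)$. By the Euclidean algorithm we reach $a=b$.

Moves preserve the greatest common divisor of the slopes. So for the last assertion it suffices to find a chain for which it equals $1$. Apply Lemma~\ref{lem:zoom} to the face that contracts both bubbles. Each of the two factors is the curve parametrizing an elliptic curve with a non-zero $d$-torsion point. Its components are distinguished by the order of the point. This is the irreducibility of modular curves and, in characteristic $p$, Igusa's theorem \cite[Chapters 10 and 12]{KM85}.

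The image of $Z$ is dense in a product of two components, say of orders $d/r_1$ and $d/r_2$. The $i$-th component contains the Tate curves $K^\times/q^{\ZZ}$ with the point $q^{r_i/d}$. Hence the chain with bubbles $(r_i,d-r_i)$ belongs to $\CT(V')$.

Suppose that a prime $l$ divides $r_1$, $r_2$, and all $a_i$. Take a general curve in $V'(K)$ whose reduction is a general point of $Z$. The class of $\dv(x)/l$ has order $l$, because $r(V)=1$. The Jacobian has good reduction, which is ordinary if $p>0$, and the class reduces to zero. But in equal characteristic such a reduction is injective on torsion points. This is a contradiction.
\end{proof}

We now lift these cells to $V$. Take a chain, or a cell from Lemma~\ref{lem:euclid}, in which each of the two trees is a path with legs attached to it. We call this path the \emph{spine}. Order the legs so that $b_i/|a_i|$ does not decrease as one moves inward from the outer end of the spine. Attach the vertical legs as follows:
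\begin{itemize}
\item one unit leg on each of the two outermost legs, the left one to the left of all other vertices;
\item the vertical legs that are not unit legs at distinct points of an edge of slope $d$ between the two trees;
\item $8-2g$ further unit legs anywhere off the cycles, keeping the graph $3$-valent.
\end{itemize}

\begin{lem}\label{lem:lift}
The remaining $2g$ unit legs can be attached on the cycles so that the result is a separated cell of $\CT(V)$. If we start from a cell of Lemma~\ref{lem:euclid}, then the result can be chosen to be good.
\end{lem}

\begin{proof}
Choose $(C,x)\in V'(K)$ of the given type, and choose points of $C$ that realize the legs attached so far. Choose $g$ more points that retract to general points of $g$ edges whose complement is a spanning tree. The class of the sum of the last $g$ unit points is now determined. It is effective by Riemann--Roch, and its image in $\Pic^g(\Gamma)$ is general. So these $g$ points retract to interior points of $g$ edges whose complement is a spanning tree, and avoid the points chosen earlier. We obtain a curve in $V(K)$ with $3$-valent tropicalization.

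To check regularity, let $\psi=(\psi_1,\psi_2)$ be as in the definition. Comparing the two edges adjacent to a unit leg on a cycle shows that $\psi_2$ vanishes there. Hence $\psi_2=0$, and then $\psi_1=0$ by regularity in rank one. By Lemma~\ref{lem:moves}(1), the type belongs to $\CT(V)$.

Consider two parallel legs on a spine. The outward slope of a spine edge between them is the sum of the slopes of the legs beyond it. These legs include a unit leg, so the ratio $b/|a|$ of this edge is strictly smaller than that of our two legs. Thus, the outer of the two legs lies on a lower line, provided that any unit legs on the inner one are attached close to the spine. The upward legs lie on distinct lines, and the leftmost unit leg is alone on its line. So the cell is separated.

Finally, let $e$ be a non-separating edge of slope zero in rank one. Take it very long, and choose the first spanning tree to contain it. At most one unit leg is then attached to $e$. So $e$ has one vertical slope, or two that differ by $1$. The vertical displacement along $e$ equals that along a path avoiding $e$, and hence is bounded independently of $\ell(e)$. Therefore one of these slopes is zero.
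\end{proof}

\subsection{Curves of arbitrary genus}

\begin{prop}\label{prop:good}
If $V$ is a Severi component of genus $g\ge2$, then $\CT(V)$ contains a good cell.
\end{prop}

\begin{proof}
For $g\le4$ this follows from Lemmas~\ref{lem:euclid} and~\ref{lem:lift}. Let $g\ge5$, and let $A$ be a configuration. We use induction on the area of $\Delta$. An extension of a good cell is good. So by Lemma~\ref{lem:gluing} we may assume that every proper convex subpolygon $P\supset\sigma$ with vertices in $A$ has at most one point of $A$ in its interior.

\smallskip
\emph{Step 1: $\Delta$ is a triangle with base $\sigma$.}
Otherwise, $\Delta$ has adjacent vertices $z_1,z_2\notin\sigma$. At least $g-2$ points $b\in A\cap\Delta^\circ$ lie on the boundaries of both polygons $\conv(A\setminus\{z_i\})$.

For such a $b$, write points of the plane as $b+\lambda_1(z_1-b)+\lambda_2(z_2-b)$. Supporting half-planes of the two polygons at $b$ have the form $\lambda_1\le\kappa_1\lambda_2$ and $\lambda_2\le\kappa_2\lambda_1$, with $\kappa_i\ge0$. Their intersection is a line, or lies in the positive quadrant, or lies in the negative quadrant. It contains $A\setminus\{z_1,z_2\}$. This set is not collinear, and has a point farther than $b$ from the line $z_1z_2$. So the third case holds. Then $b$ is strictly closer to the line $z_1z_2$ than any other point of this set. Hence $b$ is unique, a contradiction.

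\smallskip
Write $\Delta=\conv(\sigma,z)$ and $P=\conv(A\setminus\{z\})$. Let $j\le1$ be the genus of the component $V_P$ given by Lemma~\ref{lem:gluing}. Call the points of $A\cap\Delta^\circ\cap\partial P$ \emph{hidden}. There are $g-j\ge4$ of them.

\smallskip
\emph{Step 2: Three hidden points lie at the top of $P$.}
In this case $P$ has a horizontal top side of length less than ten. So the degree of $V_P$ has an upward leg of multiplicity $w\le4$. Apply Lemma~\ref{lem:lift} to a chain for $V_P$, attaching $w$ unit legs to this leg. The edge joining this branch to the chain has slope zero. In an extension, the upward leg is connected to the rest of the curve through the triangles at $z$. So the edge is non-separating, and the extension is good.

\smallskip
\emph{Step 3: Otherwise, we choose a leg to bend.}
Now at least two hidden points lie below the top of $P$, on its left or right boundary.

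In an extension, the part of $\partial P$ visible from $z$ is divided by points $c_0,\dots,c_m$, numbered from left to right. Let $u_s$ be the vertex dual to the triangle $c_{s-1}c_sz$. Let $e_s$ be the edge dual to $c_{s-1}c_s$, with outward slope $\varphi_s$, and let $f_s$ be the edge joining $u_s$ to $u_{s+1}$. Up to reflection in a vertical line, we will find an extension in $\CT(V)$ and an index $i$ with the following properties:
\begin{itemize}
\item $e_i$ and $e_{i+1}$ point to the left;
\item in the construction of Lemma~\ref{lem:lift}, five unit legs have been attached to the leg that becomes $e_{i+1}$;
\item $\varphi_i$ lies in the cone spanned by $\varphi_{i+1}$ and $\varphi':=\varphi_{i+1}+(0,-5)$, but not on the ray of $\varphi'$.
\end{itemize}

Suppose first that one of the hidden points below the top is not a vertex of $P$. Then the side containing it is dual to at least two parallel legs. Attach the five unit legs to the innermost of them, close to the spine. By the proof of Lemma~\ref{lem:lift}, this leg lies on the highest of the parallel lines. So it is preceded by a parallel leg, as required.

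Suppose now that all these points are vertices. Along the left boundary of $P$, the horizontal distance from the left side of $\Delta$ is a convex function of the height. It vanishes at the bottom, and so is non-decreasing. The same holds on the right. The total increase of the two functions is less than ten. Therefore one of our points, say $c_i$ on the left, is followed by a side $c_ic_{i+1}$ along which the increase is less than five. Then $c_{i+1}-(5,0)$ lies strictly to the left of the line $c_{i-1}c_i$. This is the required condition on $\varphi_i$, and we attach the five unit legs to $e_{i+1}$.

\smallskip
\emph{Step 4: A move on $f_i$ increases the genus inside $P$.}
We construct a solution of the linear equations of this cell in which $\ell(f_i)<0$ and all other lengths are non-negative. For $\varepsilon\ge1$, set $\varepsilon_s=1$ if $s\le i$, and $\varepsilon_s=\varepsilon$ if $s>i$. Define $h(u_s)$ by
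\[\langle h(u_s),z-c_{s-1}\rangle=\varepsilon_{s-1},\qquad \langle h(u_s),z-c_s\rangle=\varepsilon_s.\]
For $s\ne i+1$, the point $h(u_s)$ is a positive multiple of $\varphi_s$. As $\varepsilon$ increases from $1$, the point $h(u_{i+1})$ starts on the ray of $\varphi_{i+1}$ and moves along the line of $f_i$, turning toward $\varphi'$. Stop just after it passes $h(u_i)$. It then lies in the cone spanned by $\varphi_{i+1}$ and $\varphi'$.

Map all vertices of the cell of $V_P$ to the origin, except for the five vertices that carry the five unit legs. Map these to the point of the ray of $\varphi'$ from which $h(u_{i+1})$ is reached in the direction $\varphi_{i+1}$. For $s\ne i$, the points $h(u_s)$ and $h(u_{s+1})$ keep their angular order, so $\ell(f_s)\ge0$. This is the desired solution.

On the segment from an interior point of the cell to this solution, there is a point at which only $f_i$ has length zero. Make the move for which $e_i$ and $e_{i+1}$ meet at a common vertex. The result is an extension of a separated cell of genus $j+1$. Its polygon $P^-$ is obtained from $P$ by replacing $c_{i-1}c_i$ and $c_ic_{i+1}$ with $c_{i-1}c_{i+1}$. Lemma~\ref{lem:gluing} gives a component $V_{P^-}$ of genus $j+1$.

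If $j=1$, then $\CT(V_{P^-})$ contains a good cell, and we are done. If $j=0$, apply Theorem~\ref{thm:embedded} to $V_{P^-}$ and extend. The extension is dual to a triangulation of $\Delta$, and its vertex set is a configuration with $j=1$. We repeat Steps 2--4 for this configuration.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:degeneration}}
Let $\Theta\in\CT(V)$ be good, with non-separating edge $e$ of slope zero. If $g=2$, choose it so that its horizontal slopes have no common divisor. This is possible by Lemmas~\ref{lem:euclid} and~\ref{lem:lift}.

The length of $e$ is an unconstrained coordinate on $M_\Theta$. So some face $W$ of $\Lambda$ maps injectively onto a subset of full dimension that contains a ray in this direction. All lengths are non-negative on $W$. Hence, along one of the rays of the orthant factor of $W$, the length of $e$ increases and the other lengths are constant. Let $B$ be the corresponding horizontal divisor.

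The general stable curve over $B$ is irreducible and has one node. After multiplication by powers of a local equation of $B$, the functions $x$ and $y$ restrict to functions on this curve with the divisors prescribed by $\nabla$. On the normalization we obtain a parameterized curve of genus $g-1$. Its image lies in $\overline V$, because $V$ is $T$-invariant.

For the $K$-points of $B$ that specialize to the stratum of $W$, the tropicalization is obtained by deleting $e$ from a curve in $\alpha(W)$, up to translation. Since $\Theta$ is separated, the general such map is birational. The remaining lengths show that the image of $B$ in $\overline\CM_{g,n}$ has dimension $n+g-4$. A birational map identifies only finitely many pairs of points. So the normalizations and their $T$-translates form a family of dimension $n+g-2$. It is dense in a Severi component $U\subset\overline V$.

The index $r(U)$ divides all horizontal slopes of $\Theta$. This gives $r(U)=1$ when $g=2$. Suppose that $p\mid r(U)$, and take a general curve in $V(K)$ of type $\Theta$. The $p$-torsion class $\dv(x)/p$ has trivial image in the tropical Jacobian. For a Mumford curve, the kernel of tropicalization is the group of homomorphisms from $H_1(\Gamma,\ZZ)$ to the units of the valuation ring \cite{BR15}. It has no $p$-torsion in characteristic $p$. So $x$ is a $p$-th power, which contradicts $r(V)=1$. \qed

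\section{Curves of genus one}\label{sec:one}

From now on, \emph{nodal} includes the requirement that the $n$ boundary points are distinct smooth points of the image. Recall that $d$ is the degree of $x$, which equals the height of $\Delta$.

\begin{prop}\label{prop:one}
Let $r$ be a positive common divisor of the $a_i$.
\begin{enumerate}
\item There is at most one Severi component of genus one and index $r$.
\item If $p\nmid r$ and $d\ge2r$, then such a component exists, and its general curve is nodal.
\item If $r=1$ and $d\ge2$, then the monodromy group of the nodes is the full symmetric group.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Set $a=\gcd(a_i)$. On a curve $E$ of genus one, the largest power of which $x$ admits a root is $r$ if and only if $\tau=\sum(a_i/a)p_i\in\Pic^0(E)$ has order $a/r$. The pairs $(E,\tau)$ with $\tau$ of given order form an irreducible family \cite[Chapters 10 and 12]{KM85}. The integers $a_i/a$ are coprime, so the map $(E,p_i)\mapsto(E,\tau)$ is smooth with irreducible fibers. The same is true of $\CM_{1,\nabla}\to\CM_{1,\nabla'}$. So the locus of index $r$ is irreducible.

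(2) Consider the Tate curve $K^\times/q^\ZZ$. Place the zeros of $x$ at points of valuation zero, and the poles at points with the valuation of $q^{r/d}$, so that $\prod p_i^{a_i/r}=q$. Then $x$ has an $r$-th root whose slopes on the two arcs of the skeleton are $1$ and $d/r-1$. So the locus of index $r$ is not empty. On this locus $x$ is separable.

We claim that for general $(E,x)$, the form $dx/x$ does not vanish at any $p_i$ with $a_i\neq 0$ and $p\mid a_i$. If $p\mid a$, then it is a non-zero regular form, and the claim is clear. Otherwise, choose general points $t_i\in\PP^1$, and set $x_0=\prod(t-t_i)^{-a_i/a}$. Glue two distinct general points at which the values of $x_0$ differ by a primitive $(a/r)$-th root of unity. Such points exist because $d\ge2r$. The resulting nodal curve deforms to curves of index $r$, since torsion of order prime to $p$ lifts. On it, $dx/x=-\sum a_j\,dt/(t-t_j)$. This form is non-zero and does not depend on $t_i$, so it does not vanish at $t_i$. The claim follows.

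Fix a general $(E,x)$, and general positions for the points with $a_i=0$ other than the unit points. Then $y$ varies in the space $\mathcal W$ of sections of a line bundle of degree ten. Its restriction to any subscheme of length at most nine is arbitrary. Let $Y\subset E\times E$ be the reduced curve residual to the diagonal in $E\times_{\PP^1}E$. Counting conditions shows that a general $y$ has the following properties:
\begin{itemize}
\item $dy\ne0$ at the unmarked ramification points of $x$;
\item if $q_1\ne q_2$ are unmarked points with $f(q_1)=f(q_2)$, then $x$ is unramified at both, and $(q_1,q_2)$ is a simple zero of $y(q_1)-y(q_2)$ on $Y$;
\item no three unmarked points have the same image;
\item $x$ is unramified and takes distinct values at the points with $a_i=0$.
\end{itemize}

It remains to consider the points with $a_i\ne0$. Let $(a',b')$ be the primitive vector in the direction of $(a_i,b_i)$. Then $x^{b'}y^{-a'}$ is a coordinate on the corresponding toric divisor. The $1$-jets of $y$ at any two marked points are independent, so the boundary points are distinct. The logarithmic derivative $b'\,dx/x-a'\,dy/y$ does not vanish at $p_i$. For $p\nmid a'$ this follows from the generality of $y$, and for $p\mid a'$ from the claim. So the image is smooth at the boundary, and the general map is birational and nodal.

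(3) On the Tate curve above, the valuation of $K(x)$ at the middle of the image of the skeleton has exactly two extensions, of local degrees $1$ and $d-1$. So the monodromy group of $x$ is $2$-transitive, and $Y$ is integral. The same then holds for general $(E,x)$.

Let $\overline Y$ be the normalization of the curve of unordered pairs in $Y$. Let $Y^\circ\subset\overline Y$ be the open set of pairs of distinct, unmarked, unramified points. The differences $y(q_1)-y(q_2)$ define a linear system on $\overline Y$, parametrized by $\mathcal W$. For general $y$, its moving part is the set of nodes.

Jets of $y$ of total length at most eight are independent. So each of the following subschemes of $Y^\circ$ imposes independent conditions on $\mathcal W$: two distinct points, a triple point, and two distinct double points. The first fact shows that the space of sections with an ordered pair of nodes is irreducible. Hence the monodromy group is $2$-transitive.

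By the other two facts, the sections with a double zero in $Y^\circ$ form an irreducible hypersurface. Its general member has exactly one double zero in $Y^\circ$, and no zero of higher order there. The tangent lines to the image of $\overline Y$ at two distinct points of $Y^\circ$ are disjoint. So a general tangent line avoids the image of the finite set $\overline Y\setminus Y^\circ$, and the general member of the hypersurface has no moving zero in this set. The universal moving zero locus is a vector bundle over $\overline Y$, and hence smooth. It is generically \'etale over $\mathcal W$. Its inertia along the hypersurface is therefore a transposition. A $2$-transitive group that contains a transposition is symmetric.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

Set $I=|\Delta^\circ\cap\ZZ^2|$. This is the arithmetic genus of the curves in $|\CL|$.

\subsubsection*{Step 1: Reduction to index one}
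Let $r$ divide all $a_i$, and set $\nabla_r=\big((a_i/r,b_i)\big)$. Its polygon is $\Delta$ with the lattice $\ZZ\times r\ZZ$. The map $(x,y)\mapsto(x^r,y)$ is a finite map from $\CM_{g,\nabla_r}$ onto the locus in $\CM_{g,\nabla}$ where $x$ is an $r$-th power. If $(x^r,y)$ is birational, then so is $(x,y)$. Conversely, by Theorem~\ref{thm:embedded}, every Severi component of degree $\nabla_r$ has a tropicalization with a unit leg alone on its line. This persists under the map, so the image contains birational maps. All Severi components have dimension $n+g-1$. We obtain a bijection between the components of index $1$ for $\nabla_r$ and those of index $r$ for $\nabla$. It respects inclusions of closures.

\subsubsection*{Step 2: Branches at a nodal curve}
The space $\CP$ is an affine bundle of rank $I$ over the space of boundary points. These satisfy a single relation $\prod\xi_i^{\gcd(a_i,b_i)}=\pm1$, in which the unit points have exponent one. So $\CP$ is smooth of dimension $n-1+I$ wherever the $\xi_i$ are distinct.

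Let $C_0\in\CP$ be an integral nodal curve. Each node persists along a smooth hypersurface germ, whose tangent space is given by vanishing at the node. The polynomials supported in $\Delta^\circ$ are the sections of the dualizing sheaf of $C_0$, and the nodes impose independent conditions on them. So these hypersurfaces have normal crossings. For each set $N$ of nodes there is thus a smooth \emph{branch} of curves in which exactly the nodes in $N$ are smoothed. The germ at $C_0$ of the closure of any Severi component of degree $\nabla$ is a union of such branches.

Suppose that $C_0$ is general in a component of index $r$, with $p\nmid r$. Write $x=x_0^r$ on the normalization. For each node, the ratio of the two values of $x_0$ is an $r$-th root of unity $\zeta$, defined up to inversion. The index of any branch divides $r$. For $s\mid r$, the $s$-torsion of the relative Jacobian is \'etale. So $x$ is an $s$-th power along the branch of $N$ if and only if $\dv(x)/s$ is principal on the partial normalization of $C_0$ that retains the nodes in $N$. This holds if and only if
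\begin{equation}\label{eq:index}
\zeta^{r/s}=1\quad\text{for all nodes in }N.
\end{equation}

\subsubsection*{Step 3: The closure of any component $V$ of index one contains $V_1^1$}
We use induction on $g$, for all degrees simultaneously. For $g\le2$ this follows from Proposition~\ref{prop:one}(1) and Theorem~\ref{thm:degeneration}.

Let $g\ge3$. Let $U\subset\overline V$ be given by Theorem~\ref{thm:degeneration}, and set $r=r(U)$, so that $p\nmid r$. By Step 1 and induction, $\overline U$ contains $V_1^r$. Let $C_0$ be a general curve of $V_1^r$. It is nodal by Proposition~\ref{prop:one}(2).

A branch of $\overline U$ at $C_0$ smooths $g-2$ nodes. By \eqref{eq:index}, all of them have $\zeta=1$. This branch lies in a branch of $\overline V$, which smooths one more node. Since $r(V)=1$, the root of unity at that node has order $r$. The branch that smooths only this node lies in $\overline V$, and it has genus two and index one. So its closure contains $V_1^1$.

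\subsubsection*{Step 4: Conclusion}
A component of genus $g$ can exist only if $g\le I$. Conversely, let $1\le g\le I$. Then $d\ge2$, so $V_1^1$ exists and its general curve has $I-1$ nodes. Smoothing any $g-1$ of them gives a branch of genus $g$ and index one. By Proposition~\ref{prop:one}(3), the monodromy permutes these branches transitively, so they all belong to one component. By Step 3, this is the only component of index one. Its closure contains the branches of all smaller positive genera. Together with Step 1, this proves (1) and (2). The monodromy is also transitive on these branches together with an ordering of the persisting nodes, which proves (4).

If $p\nmid r$, then the closure of $V_g^r$ contains the nodal curves of $V_1^r$. So the general curve of $V_g^r$ is nodal. If $p\mid r$, then $dx=0$. The form $dy/y$ has at least ten poles, and hence has a zero. At this zero the logarithmic derivatives of all monomials vanish. If it is a marked point, then its tangency order is divisible by $p$. In either case $f$ is not an immersion there, and the image is not nodal. This proves (3). \qed

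\begin{proof}[Proof of the Corollary]
Choose coordinates in which the long side is the bottom side, and take all vectors of $\nabla$ to be primitive. A curve in $V^{\rm irr}_{g,\Delta}$ is determined, up to the torus action, by its normalization with one effective divisor for each side of $\Delta$. These data are subject to $2g$ equations. So every component of the Severi variety has dimension at least $n+g-1$. The curves whose normalization has fewer than $n$ boundary points form families of smaller dimension \cite[Theorem 1.2(1)]{Tyo13}. Hence the image of $V_{g,\nabla}$ is dense in $V^{\rm irr}_{g,\Delta}$. The index depends only on the image curve, so distinct components have distinct images. Finally, the affine sublattices that contain $\partial\Delta\cap\ZZ^2$ are exactly the lattices $\ZZ\times r\ZZ$ with $r$ dividing all $a_i$.
\end{proof}

\end{document}
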